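\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Os}{O^{*}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ycal}{\mathcal{Y}}
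\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title{Continuous families of embedded minimal surfaces by sliding catenoidal necks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g$ be any metric of positive Ricci curvature on a closed $3$-manifold and let $K\subset\R$ be any nonempty compact set. Using gluing methods, we find in each $C^\infty$ neighborhood of $g$, for every sufficiently large genus, a conformal metric whose space of embedded minimal surfaces of that genus has an open and closed subset homeomorphic to $K$. In particular the metrics that carry a continuous family of closed embedded minimal surfaces are dense, and the finiteness in each genus that holds for generic metrics of positive Ricci curvature holds on no open set of them. Each surface resembles two copies of a fixed minimal surface joined by many small catenoidal necks. The necks are strung along closed curves, and the families arise by sliding them along these curves.
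\end{abstract}

\maketitle

\section{Introduction}

Choi and Schoen \cite{CS} proved that in a closed $3$-manifold of positive Ricci curvature the closed embedded minimal surfaces of a given genus form a compact space. By White's bumpy metrics theorem \cite{Wh} this space is finite, in every genus, for a generic such metric; see \cite{CLW} for recent work on counting its points. Much less is known for any particular metric. In the round $\Sph^3$ the Clifford torus is the only example of genus one \cite{Br}, and the Lawson surfaces $\xi_{m,1}$ are isolated up to congruence \cite{KW}, but it is a long-standing question whether there is a continuous family of noncongruent closed embedded minimal surfaces. The continuous families known to us in positive Ricci curvature come from special ambient geometry, such as a continuous isometry group or the Zoll-type metrics of Ambrozio, Marques, and Neves \cite{AMN}. One might therefore expect finiteness to hold on a large open set of metrics, at least below a fixed area. We show that it holds on no open set at all.

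Our surfaces are \emph{doublings}. Kapouleas and Yang \cite{KY} doubled the Clifford torus by joining two nearby copies of it with catenoidal necks, and Wiygul \cite{Wi} stacked any number of copies. Kapouleas \cite{Kap} doubled the equatorial sphere, with necks along parallel circles, by introducing singular solutions of the Jacobi equation. Kapouleas and McGrath \cite{KM} turned that method into a general gluing theorem, and Chu and Stern \cite{ChS} have doubled surfaces of index one in generic metrics. In \cite{KY} and \cite{Wi} the whole lattice of necks can be translated along the torus, because such translations are ambient isometries. The observation behind the present article is that a motion of this kind survives, to every order in the spacing of the necks, when there are no isometries.

We now describe the construction in rough terms. Let $\Sigma$ be a two-sided minimal surface with Jacobi operator $\Delta+V$, where $V>0$. We first find, by a variational argument, a union $\Gamma$ of smooth closed curves on $\Sigma$ and a positive function $u$ that solves the Jacobi equation off $\Gamma$, is constant on $\Gamma$, and increases at equal rates on its two sides. This function is the limiting profile of the gap between the two sheets. We then place $n$ necks on $\Gamma$, evenly spaced with respect to the measure $(\Delta+V)u$, and slide them all by a common parameter $s$. Their waists are exponentially small in $n$.

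The surface built from these data can be corrected to minimality only if three \emph{matching conditions} hold at each neck. The quantities that must vanish are Riemann sums along $\Gamma$, and their values for all necks and all $s$ fit together into three smooth functions on $\Gamma$. By adjusting $V$ and the waists slightly we make these functions smaller than any given power of $1/n$. There is one obstruction for each component of $\Gamma$, namely the total force along it, and it is removed by the symmetry of the Green's function. Once the errors are this small, we can afford to change the metric separately near each neck. In this way we obtain a minimal surface lying in a family whose mean curvature vanishes to any prescribed order in $s$. A last, local change of metric makes the family exactly minimal and then selects any compact subset of it.

The ansatz and the matching conditions are those of \cite{Kap} and \cite{KM}, and our treatment of the linearized equation follows the scheme of \cite[Section 5]{Wi}. We include proofs because we need bounds on derivatives of all orders with respect to the parameters. The passage from degeneracy of high order to an interval of solutions is modeled on the work of Gonchenko, Shil'nikov, and Turaev \cite{GST} and of Kaloshin \cite{Kal} on periodic points in Newhouse domains. Our main result is the following; a more general version appears as Theorem \ref{mainthm}.

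\begin{theorem}[The main theorem in positive Ricci curvature]
\label{introthm}
Let $g$ be a smooth metric of positive Ricci curvature on a closed $3$-manifold, let $\mathcal U$ be a $C^\infty$ neighborhood of $g$, and let $K\subset\R$ be compact and nonempty. For every sufficiently large integer $m$ there is a metric $g'\in\mathcal U$, conformal to $g$, whose space of closed embedded minimal surfaces of genus $m$ has an open and closed subset homeomorphic to $K$. The areas of the surfaces in this subset are bounded in terms of $g$ alone.
\end{theorem}

\begin{remark}[The round sphere]
The theorem applies to the round $\Sph^3$, but it perturbs the metric and so does not answer the question about the round metric itself. It shows that isolation of embedded minimal surfaces cannot follow from any condition, open in $C^\infty$, on a metric of positive Ricci curvature. The metrics we produce are smooth but not real analytic.
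\end{remark}

\begin{remark}[Other ambient manifolds]
The curvature hypothesis is used only to supply one two-sided embedded minimal surface with $\abs{A}^2+\Ric(\nu,\nu)>0$. On every closed $3$-manifold the metrics with a nondegenerate surface of this kind form a $C^\infty$-open set. This set is $C^0$-dense, since a $C^0$-small conformal factor can have arbitrary first and second normal derivatives along a given surface.
\end{remark}

\subsection*{Outline of the presentation}
Section \ref{initial} contains the construction of $\Gamma$ and of the initial surfaces. In Section \ref{balancing} we balance the sliding necks to all orders and study the dependence of the matching conditions on the parameters. In Section \ref{geometry} we estimate the geometry of the initial surfaces, and in Section \ref{linop} we solve the linearized equation. Section \ref{main} treats the nonlinear problem and completes the proof.

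\section{Initial surfaces}
\label{initial}

Throughout, $(M,g)$ is a closed Riemannian $3$-manifold and $\Sigma\subset M$ is a closed, connected, two-sided, embedded minimal surface, with induced metric $h$, Laplacian $\Delta$, and
\[
V_0:=\abs{A}^2+\Ric(\nu,\nu)>0 .
\]
Our sign convention is $H=-\operatorname{div}\nu$, so that the linearization of the mean curvature at $\Sigma$ is $\Delta+V_0$. We fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection*{Conformal changes}
Let $z$ be the signed distance to $\Sigma$ and fix a small $z_0>0$. For $V,\omega\in C^\infty(\Sigma)$ we set
\begin{equation}
\label{conformal}
g[V,\omega]:=e^{2\psi}g,\qquad
\psi:=\chi(\abs{z}/z_0)\left(\omega+\tfrac14z^2\left(V_0-V-e^{-\omega}\Delta e^{\omega}\right)\right).
\end{equation}
In this metric $\Sigma$ is still minimal and has induced metric $e^{2\omega}h$. The second variation of area at the graph $z=f$ is
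\[
\int_\Sigma e^{2\omega}\left(\abs{\nabla f}^2-(V_0-2\psi_{zz})f^2\right)dA_h
=\int_\Sigma\left(\abs{\nabla(e^\omega f)}^2-V(e^\omega f)^2\right)dA_h ,
\]
so the Jacobi operator is $e^{-2\omega}(\Delta+V)$. After replacing $g$ by $g[V_0+\epsilon,0]$ for a small constant $\epsilon$, we assume from now on that $\Delta+V_0$ is invertible.

For $V$ near $V_0$ let $G=G_V$ be the symmetric kernel with $(\Delta+V)G(\cdot,p)=2\pi\delta_p$. Write $d$ for distance in $h$. By Hadamard's parametrix construction, for each $j$ we have near the diagonal
\begin{equation}
\label{Hadamard}
G=G_1\log d+G_2,\qquad G_1=1+O(d^2),
\end{equation}
where $G_1$ is smooth, $G_2$ is $C^j$, and both depend smoothly on $V$. The function $R(p):=G_2(p,p)$ is smooth. By symmetry $d_1G_2(p,p)=\frac12dR(p)$, where $d_1$ is the differential in the first variable.

\subsection*{The curves}
The equation solved in the next proof is a two-phase version of the unstable free boundary problem of Monneau and Weiss \cite{MW}. As in their work, singular points are excluded by a second variation.

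\begin{lemma}[The limit configuration]
\label{limit}
There are a nonempty smooth closed embedded $1$-manifold $\Gamma\subset\Sigma$ and a function $w\in C^1(\Sigma)$, smooth up to $\Gamma$ from each side, such that
\[
(\Delta+V_0)w=-V_0\sgn w,\qquad \Gamma=\{w=0\},\qquad \nabla w\neq0\ \text{ on }\Gamma .
\]
\end{lemma}

\begin{proof}
For measurable $\sigma:\Sigma\to[-1,1]$ let $w_\sigma:=-(\Delta+V_0)^{-1}(V_0\sigma)$ and $I(\sigma):=\int V_0\sigma w_\sigma$. The quadratic form $I$ is weakly continuous, so it has a maximizer $\sigma$. Put $w:=w_\sigma$, which lies in $W^{2,p}$ for all $p<\infty$. The first variation gives $\sigma=\sgn w$ almost everywhere on $\{w\ne0\}$. On $\{w=0\}$ we have $\Delta w=0$, and hence $\sigma=0$, almost everywhere. Thus $w$ solves the equation.

Let $E$ be a subset of $\{0\le w\le t\}$ contained in a ball of small radius $\rho$. Then $\sigma-1_E$ is a competitor, so $I(1_E)\le2\int_EV_0w\le Ct\abs{E}$. On the other hand \eqref{Hadamard} and $V_0>0$ give $I(1_E)\ge C^{-1}\abs{E}^2\log(1/\rho)$. Hence
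\begin{equation}
\label{thin}
\abs{E}\le\frac{Ct}{\log(1/\rho)},
\end{equation}
and the same holds for subsets of $\{-t\le w\le0\}$. In particular $\abs{\{\abs{w}\le t\}}\le Ct$ for all $t>0$. Moreover no component $E$ of $\{w\neq0\}$ lies in a sufficiently small ball. Indeed $\Delta w$ is bounded and $w=0$ on $\partial E$, so $\sup_E\abs{w}\le C\abs{E}$, which contradicts \eqref{thin}.

Suppose that $w(p)=0$ and $\nabla w(p)=0$. Then $w$ has a zero on each small circle about $p$. For if $w$ were, say, positive on such a circle, it would be nonnegative inside by the previous paragraph, hence superharmonic there, and hence positive at $p$. Since $\Delta w$ is bounded, $\abs{\nabla w}\le C\rho\log(1/\rho)$ on the circle of radius $\rho$. So for $\sqrt t\le\rho\le\rho_0$ this circle contains an arc of length $t/(C\rho\log(1/\rho))$ on which $\abs{w}\le t$. It follows that
\[
\frac{\abs{\{\abs{w}\le t\}}}{t}\ge\frac1C\int_{\sqrt t}^{\rho_0}\frac{d\rho}{\rho\log(1/\rho)}\longrightarrow\infty\qquad(t\to0),
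\]
a contradiction. Thus $\nabla w\ne0$ on $\Gamma:=\{w=0\}$. If $\Gamma$ were empty, we would have $\sigma\equiv\pm1$ and so $w\equiv\mp1$, contrary to $\sigma=\sgn w$.

Smoothness follows by the partial hodograph transform \cite{KNS}. Near a point of $\Gamma$ take isothermal coordinates with $w_{x_2}>0$, and regard $x_2$ as a function of $(x_1,w)$. It solves a quasilinear elliptic equation whose only nonsmooth ingredient is the function $\sgn w$ of the second independent variable. Difference quotients and $W^{2,p}$ estimates show that all its $x_1$ derivatives lie in $W^{2,p}$. Hence $\Gamma$ is smooth, and boundary regularity for the Dirichlet problem applies on each side.
\end{proof}

We set $u:=c(1+\abs{w})$. Then $(\Delta+V_0)u$ is $2c\abs{\nabla w}$ times arclength on $\Gamma$, and we choose the constant $c>0$ so that this measure has mass $2\pi$. We parametrize $\Gamma$ by
\[
\gamma:\T=\bigsqcup_a\T_a\to\Gamma,\qquad \T_a=\R/\ell_a\Z,\qquad\sum_a\ell_a=1,
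\]
in such a way that the measure becomes $2\pi\,dy$. For a function $U$ that is continuous, and smooth up to $\Gamma$ from each side, let $\langle dU\rangle$ be the mean of its two one-sided differentials along $\Gamma$. Then
\begin{equation}
\label{uprops}
u=\int_\T G_{V_0}(\cdot,\gamma(y))\,dy,\qquad u\ge c,\qquad u|_\Gamma=c,\qquad\langle du\rangle=0 .
\end{equation}

\subsection*{Configurations}
The number $n$ of necks will always be taken sufficiently large. We use the scales
\[
\tau:=e^{-cn},\qquad r_2:=\tau^{3/4},\qquad r_1:=\tau^{1/2},\qquad\delta:=n^{-2}.
\]
Our data will depend smoothly on finitely many real parameters. We say that a quantity is $\Os(a)$ if, for each $j\geq0$, its parameter derivatives of order $j$ are bounded by $n^{C_j}a$, with $C_j$ independent of $n$. Any positive power of $\tau$ absorbs these losses.

\begin{definition}[Configurations]
\label{config}
A \emph{configuration} consists, for each large $n$, of a metric $\hat g=g[V,\omega]$, points $p_1,\dots,p_n\in\Sigma$, waist radii $\tau_i\in[\tau/2,2\tau]$, and affine functions $\kappa_i$ on $T_{p_i}\Sigma$, such that
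\begin{enumerate}[(i)]
\item $V-V_0$ and $\omega$ tend to $0$ in $C^6$ and are $\Os(1)$ in every $C^j$;
\item $d(p_i,p_j)\ge1/(Cn)$ for $i\ne j$;
\item $p_i$, $\tau_i/\tau$, and $\kappa_i/\tau$ are $\Os(1)$.
\end{enumerate}
\end{definition}

Given a configuration, let $\hat L:=e^{-2\omega}(\Delta+V)$, and let $z$ now denote signed distance to $\Sigma$ in $\hat g$. Near each $p_i$ we use the Fermi coordinates $(x,z)$, where $x$ is a normal coordinate for $e^{2\omega}h$ centered at $p_i$. Let $r$ be a smooth nondecreasing function of the distance to $\{p_i\}$, equal to $\abs{x}$ where $\abs{x}\le4\delta$ and constant where the distance exceeds $8\delta$. We write $\chi_\rho:=\chi(r/\rho)$. For a collection $\lambda=(\lambda_i)$ of affine functions of $x$, we let $\chi_\delta\lambda$ be the function equal to $\chi_\delta\lambda_i$ near $p_i$ and to zero elsewhere.

Two conventions apply to estimates of functions. First, unless a norm is specified, they include spatial derivatives measured at scale $r$. Second, to differentiate with respect to the parameters we identify nearby configurations by diffeomorphisms of $\Sigma$, with derivatives $\Os(1)$, that preserve $x/\tau_i$ on $\{r\le4\delta\}$.

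Set $\varphi:=\sum_j\tau_jG(\cdot,p_j)$. Near $p_i$ we have $\log d=\log r-\omega(p_i)-\frac12d\omega(x)+O(r^2)$. So \eqref{Hadamard} gives, for $\tau_i\le r\le4\delta$,
\begin{equation}
\label{expansion}
\varphi=\tau_i\log\frac{2r}{\tau_i}+\mu_i(x)+\Os(\tau r^2),
\end{equation}
where the \emph{mismatch} $\mu_i=\Os(\tau)$ is the affine function with
\begin{equation}
\label{mismatch}
\begin{aligned}
\mu_i(0)&=\sum_{j\ne i}\tau_jG(p_i,p_j)+\tau_i\left(R(p_i)-\omega(p_i)+\log\frac{\tau_i}{2}\right),\\
d\mu_i&=\sum_{j\ne i}\tau_j\,d_1G(p_i,p_j)+\frac{\tau_i}{2}\,d(R-\omega)(p_i).
\end{aligned}
\end{equation}

\subsection*{Assembly}
The two sheets will be the graphs of
\begin{equation}
\label{sheets}
f^\pm:=\pm\left(\varphi+\chi_\delta\lambda^\pm\right),\qquad\text{where }\ \lambda_i^\pm:=\pm\kappa_i-\mu_i .
\end{equation}
The matching conditions are $\lambda_i^\pm=0$. For $r\le\delta$ we have $f^\pm=\pm\tau_i\log(2r/\tau_i)+\kappa_i+\Os(\tau r^2)$.

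Let $S$ be the closed surface obtained from two copies $\Sigma^\pm$ of $\Sigma$ by deleting the discs $\{\abs{x}<\tau_i\}$ and identifying corresponding boundary circles. Near the $i$th circle we use the coordinates $(t,\theta)$ defined by $x=\tau_i\cosh t\,(\cos\theta,\sin\theta)$, with $\pm t\ge0$ on $\Sigma^\pm$. The surface $S$ is connected and has Euler characteristic $2e(\Sigma)-2n$, where $e(\Sigma)$ is that of $\Sigma$.

Write $\kappa_i(x)=a_i+b_i\cdot x$. Let $\mathsf R_i$ be the Euclidean rotation obtained by exponentiating $(x,z)\mapsto(-zb_i,\,b_i\cdot x)$. The $i$th catenoid is $C_i(t,\theta):=(0,a_i)+\mathsf R_i(x,\tau_it)$. The \emph{initial surface} is the map $\iota:S\to M$ which is the graph of $f^\pm$ on $\Sigma^\pm\cap\{r\ge2r_1\}$ and is given near the $i$th neck by
\begin{equation}
\label{iota}
\iota:=\chi_{r_1}C_i+(1-\chi_{r_1})\,(x,f^\pm).
\end{equation}
Since $\tau_i\abs{t}=\tau_i\log(2r/\tau_i)+O(\tau^3/r^2)$ and $b_i=\Os(\tau)$,
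\begin{equation}
\label{overlap}
C_i-(x,f^\pm)=\Os(\tau^2)\qquad\text{for }\ r_1/2\le r\le8r_1 .
\end{equation}

\section{Balancing}
\label{balancing}

In this section $O(a)$, applied to a smooth function, means bounded by $C_ja$ in each ordinary $C^j$ norm, with $C_j$ independent of $n$.

\subsection*{Sliding configurations}
Choose integers $n_a$ with $\sum n_a=n$ and $\abs{n_a-n\ell_a}\le1$. Let $y_1,\dots,y_n$ list the points of the subgroups $\Lambda_a:=(\ell_a/n_a)\Z/\ell_a\Z\subset\T_a$. Consider a pair $X=(q,V)\in C^\infty(\T)\times C^\infty(\Sigma)$ near $X_0:=(1,V_0)$. To $X$ and $s\in\R$ we associate the configuration
\begin{equation}
\label{sliding}
p_i(s)=\gamma(y_i+s),\qquad\tau_i(s)=\tau\,q(y_i+s),\qquad\omega=0,\qquad\kappa_i=0 .
\end{equation}
For $y\in\T_a$ let $m_y$ be the measure on $\T$ that has an atom of mass $1/n$ at each point of $(y+\Lambda_a)\setminus\{y\}$ and equals $\frac{n_b}{n\ell_b}\,dy'$ on each $\T_b$ with $b\ne a$. We define $\Phi_n(X):=(\Acal,\Fcal)$, a function and a covector field along $\gamma$, by
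\begin{equation}
\label{Phin}
\begin{aligned}
\Acal(y)&:=\int q(y')\,G(\gamma(y),\gamma(y'))\,dm_y(y')+\frac{q(y)}{n}\left(R(\gamma(y))+\log\frac{\tau q(y)}{2}\right),\\
\Fcal(y)&:=\int q(y')\,d_1G(\gamma(y),\gamma(y'))\,dm_y(y')+\frac{q(y)}{2n}\,dR(\gamma(y)).
\end{aligned}
\end{equation}
Riemann sums of smooth periodic functions converge faster than any power of the mesh. Applying this on the circles $\T_b$ not containing $y_i$, we see from \eqref{mismatch} that if $X=O(1)$, then as functions of $s$
\begin{equation}
\label{muPhi}
(\mu_i(0),d\mu_i)=n\tau\left(\Phi_n(X)(y_i+s)+O(n^{-j})\right)\qquad\text{for every }j .
\end{equation}
We also define
\[
\Phi_\infty(X):=\left(U\circ\gamma-cq,\ \langle dU\rangle\right),\qquad U:=\int_\T q(y)\,G_V(\cdot,\gamma(y))\,dy .
\]
By \eqref{uprops}, $\Phi_\infty(X_0)=0$.

\begin{lemma}[The continuum limit and the total force]
\label{sums}
We have $\Phi_n(X_0)=O(n^{-1/2})$. If $X=X_0+O(n^{-1/2})$ and $Y=O(1)$, then
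\[
D\Phi_n(X)Y=D\Phi_\infty(X_0)Y+O(n^{-1/2}).
\]
Moreover, for every $X$ and every $a$,
\begin{equation}
\label{totalforce}
\int_{\T_a}\left(q\,\Fcal(\gamma')+q'\Acal\right)dy=0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Hadamard}, for $y\in\T_a$, $y'=y+\eta$, and $\abs{\eta}\le\ell_a/2$, each integrand in \eqref{Phin} has the form
\[
\frac{F_0(y)}{\eta}+F_1(y,\eta)\log\abs{\eta}+F_2(y,\eta),
\]
with coefficients as differentiable as we like and depending smoothly on $X$. This form is preserved by differentiation in $X$, and in $y$ at fixed $\eta$. The first term cancels in the sum over $\eta\in\Lambda_a\setminus\{0\}$, up to one endpoint term of size $O(1/n)$. The sums of the other two terms differ from their integrals by $O(n^{-1}\log n)$. The principal value of the integral of $q\,d_1G$ is $\langle dU\rangle$, by the jump relations for a single layer potential. Since $n^{-1}\log\tau=-c$, we conclude that $\Phi_n-\Phi_\infty$ and its derivative in the direction $Y$ are $O(n^{-1}\log n)$. The first two claims follow, $\Phi_\infty$ being smooth in $X$.

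For the identity put $N(y,y'):=q(y)q(y')G(\gamma(y),\gamma(y'))$. The integrand in \eqref{totalforce} is
\[
\int\partial_1N(y,y')\,dm_y(y')+\frac1n\left(\frac12\left(q^2\,R\circ\gamma\right)'+qq'\log\frac{\tau q}{2}\right).
\]
The last term and the contributions of the circles $\T_b$ with $b\ne a$ are derivatives of periodic functions of $y$. Because $N$ is symmetric and $\Lambda_a=-\Lambda_a$, the integral of what remains is
\[
\frac1n\sum_{\eta\in\Lambda_a\setminus\{0\}}\int_{\T_a}\partial_1N(y,y+\eta)\,dy
=\frac1{2n}\sum_{\eta\in\Lambda_a\setminus\{0\}}\int_{\T_a}\frac{d}{dy}N(y,y+\eta)\,dy=0 .\qedhere
\]
\end{proof}

\begin{lemma}[The linearized limit problem]
\label{rightinverse}
Let $\alpha$ be a function and $\phi$ a covector field along $\gamma$, both $O(1)$, with $\int_{\T_a}\phi(\gamma')\,dy=0$ for every $a$. Then there is $Y=O(1)$ with $D\Phi_\infty(X_0)Y=(\alpha,\phi)$.
\end{lemma}

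\begin{proof}
For $Y=(\dot q,\dot V)$ the variation $\dot U$ of $U$ is the unique solution of
\begin{equation}
\label{Udot}
(\Delta+V_0)\dot U+\dot Vu=2\pi\dot q\,dy,
\end{equation}
and $D\Phi_\infty(X_0)Y=(\dot U\circ\gamma-c\dot q,\langle d\dot U\rangle)$. Let $b$ be the primitive of $\phi(\gamma')$ with mean zero on each circle, and put $\dot q:=(b-\alpha)/c$.

We now choose $\dot U$ first and $\dot V$ afterwards. On the two sides of $\Gamma$ prescribe for $\dot U$ the value $b$, and normal derivatives whose mean is the normal component of $\phi$ and whose jump is $2\pi\dot q/\abs{\gamma'}$. The equation $(\Delta+V_0)\dot U=0$ formally determines all higher one-sided derivatives. By Borel's lemma there is a function $\dot U$, smooth up to $\Gamma$ from each side, with these derivatives. It can be taken to be $O(1)$ on each side, since the cutoffs in Borel's construction can be chosen uniformly for a bounded family. Define $\dot V:=-u^{-1}(\Delta+V_0)\dot U$ off $\Gamma$. This function vanishes to infinite order along $\Gamma$, so it is smooth on $\Sigma$ and $O(1)$, and \eqref{Udot} holds.
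\end{proof}

\begin{prop}[Balancing to all orders]
\label{allorders}
For every $Q>0$ there are pairs $X=X_0+O(n^{-1/2})$ for which the mismatches of \eqref{sliding} satisfy $\mu_i=O(n^{-Q-1}\tau)$ as functions of $s$.
\end{prop}

\begin{proof}
By \eqref{muPhi} it suffices to find, for each $j\ge1$, pairs $X=X_0+O(n^{-1/2})$ with $\Phi_n(X)=O(n^{-j/2})$. For $j=1$ we take $X_0$. Given $X$ for some $j$, the identity \eqref{totalforce} yields
\[
\int_{\T_a}\Fcal(\gamma')\,dy=-\int_{\T_a}\left((q-1)\Fcal(\gamma')+q'\Acal\right)dy=O(n^{-(j+1)/2}).
\]
Thus $\Phi_n(X)$ meets the hypothesis of Lemma \ref{rightinverse} up to an error of this size. So there is $Y=O(n^{-j/2})$ with $D\Phi_\infty(X_0)Y=-\Phi_n(X)+O(n^{-(j+1)/2})$. By Lemma \ref{sums},
\[
\Phi_n(X+Y)=\Phi_n(X)+\int_0^1D\Phi_n(X+tY)Y\,dt=O(n^{-(j+1)/2}).\qedhere
\]
\end{proof}

\subsection*{Parameter dependence}
Fix an integer $J\ge1$, and let $X$ be given by Proposition \ref{allorders} for a large $Q$ to be chosen later. We introduce parameters that control the $J$-jets at $s=0$ of all the $\lambda_i^\pm$. Near $p_i(0)$ use the coordinates $(\xi,\eta)$ for the point at signed distance $\eta$ from $\Gamma$ over $\gamma(y_i+\xi)$, so that $p_i(s)=(s,0)$. We record an affine function at $p_i(s)$ by its value and by the two components of its differential in these coordinates. Keeping $V$ and the points $p_i(s)$, we replace the other data of \eqref{sliding} by
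\begin{equation}
\label{corrected}
\tau_i(s)=\tau\left(q(y_i+s)+\sigma_i(s)\right),\qquad
\omega=\sum_i\chi\!\left(\frac{d(\cdot,p_i(0))}{\delta}\right)\left(P_i(\xi)+\eta P_i^\perp(\xi)\right),\qquad
\kappa_i=\tau k_i(s).
\end{equation}
Here $\sigma_i$, $P_i^\perp$, and the three components of $k_i$ are polynomials of degree at most $J$, with $\sigma_i(0)=0$, and $P_i$ is a polynomial of degree at most $J+1$. Let $\zeta\in\R^{6(J+1)n}$ be the vector of all their coefficients, with the maximum norm. We restrict the parameters to
\[
\abs{\zeta}\le n^{-Q/2},\qquad\abs{s}\le n^{-3}.
\]

For $Q$ large these data form a configuration with $\mu_i=o(\tau)$. Comparing the sum $\varphi$ with the integral in \eqref{uprops}, we find $\varphi=n\tau(u+o(1))$ uniformly on $\{r\ge\delta\}$. On $\{r\le4\delta\}$ the gradient of $\varphi-\tau_i\log r$ is at most $C\tau n\log n$. Hence
\begin{equation}
\label{positive}
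\varphi\ge\frac{cn\tau}{2}\ \text{ on }\{r\ge\delta\},\qquad
\varphi=\tau_i\log\frac{2r}{\tau_i}+o(\tau)\ \text{ on }\{r\le4\delta\}.
\end{equation}

Let $\Psi(\zeta)\in\R^{6(J+1)n}$ be the list of the $J$-jets at $s=0$ of the functions $\lambda_i^\pm/\tau$.

\begin{lemma}[Parametric dependence of the mismatch]
\label{jets}
There is $C_0$, depending on $J$ but not on $Q$, such that for $n$ large in terms of $J$ and $Q$
\[
\abs{\Psi(0)}\le n^{-Q},\qquad\norm{D^2\Psi}\le n^{C_0},\qquad\norm{D\Psi(0)^{-1}}\le n^{C_0}.
\]
\end{lemma}

\begin{proof}
The first bound is Proposition \ref{allorders}. The second follows from \eqref{mismatch} and \eqref{Hadamard}, because $X=O(1)$ and the points are $1/(Cn)$ apart; the choice of $Q$ affects only constants and not exponents.

Since $\lambda_i^+-\lambda_i^-=2\tau k_i$ and $\lambda_i^++\lambda_i^-=-2\mu_i$, it remains to invert the linearization of the jets of $\mu_i/\tau$ in $(\sigma,P,P^\perp)$. Write $q_i(s)=q(y_i+s)$. By \eqref{mismatch} the three components of this linearization are
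\begin{equation}
\label{triangular}
(\mathsf M\sigma)_i-q_iP_i,\qquad(\mathsf M_1\sigma)_i-\tfrac12q_iP_i',\qquad(\mathsf M_2\sigma)_i-\tfrac12q_iP_i^\perp .
\end{equation}
The matrices depend on $s$ and have polynomially bounded derivatives, and
\[
\mathsf M_{ij}=G(p_i,p_j)\quad(i\ne j),\qquad\mathsf M_{ii}=R(p_i)+\log\frac{\tau_i}{2}+1 .
\]
Suppose that $\mathsf M(0)$ has bounded inverse. Then we can solve for given jets of \eqref{triangular} one order at a time. The first component at order $0$ determines $P_i(0)$, since $\sigma(0)=0$. If $\sigma$ and $P$ are known to order $j$, and $P^\perp$ to order $j-1$, then the last two components at order $j$ determine $P$ to order $j+1$ and $P^\perp$ to order $j$. For $j<J$, the first component at order $j+1$ then determines $\sigma$ to order $j+1$. Each step loses a fixed power of $n$.

To bound $\mathsf M(0)^{-1}$, suppose that $\mathsf M(0)v=b$ with $v,b\in\R^n$, and put $\phi:=\sum_jv_jG(\cdot,p_j)$. On the circle $\{r=e^2\tau_i/2\}$ about $p_i$ we have
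\[
\phi=v_i+b_i+o(\abs{v}),\qquad r\partial_r\phi=v_i+o(\abs{v}),\qquad\varphi=2\tau_i+o(\tau),\qquad r\partial_r\varphi=\tau_i+o(\tau).
\]
Outside these circles $\varphi$ is positive by \eqref{positive}, and $\operatorname{div}(\varphi^2\nabla(\phi/\varphi))=0$. So $\phi/\varphi$ attains its maximum on one of the circles, say the $i$th, and at that point $\partial_r(\phi/\varphi)\le0$. This inequality reads $v_i\le b_i+o(\abs{v})$. Hence $\tau\max(\phi/\varphi)\le C\abs{b}+o(\abs{v})$. Evaluating on the other circles gives $v_j\le C\abs{b}+o(\abs{v})$ for every $j$. The same applies to $-v$, so $\abs{v}\le C\abs{b}$.
\end{proof}

\section{Estimates of the initial geometry}
\label{geometry}

In this section and the next we work with an arbitrary configuration.

\subsection*{Norms}
Give $S$ the metric $r^{-2}\iota^*\hat g$, which is close to $dt^2+d\theta^2$ on the necks. For a positive weight $\varrho$ let $\norm{v}_{j;\varrho}$ be the supremum over $p\in S$ of $\varrho(p)^{-1}$ times the $C^{j,1/2}$ norm of $v$ on the unit ball about $p$. On each neck put $f^{\mathrm{odd}}(t,\theta):=\frac12\left(f(t,\theta)-f(t,\theta+\pi)\right)$. We define Banach spaces $\Xcal$ and $\Ycal$ by
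\[
\norm{v}_\Xcal:=\norm{v}_{2;(r+r_1)^{3/2}},\qquad
\norm{f}_\Ycal:=\norm{f}_{0;(r+r_1)^{3/2}}+\norm{\chi_{r_1}f^{\mathrm{odd}}}_{0;r^{3/2}} .
\]
Note that $\norm{f}_\Ycal\le C\norm{f}_{0;r^{3/2}}$. The odd part gets the stronger weight because the first Fourier mode on a catenoid produces solutions of linear growth. Our identifications between nearby configurations preserve $(t,\theta)$, and so respect this splitting.

For collections $\lambda=(\lambda_i^\pm)$ of affine functions we define
\[
\Wcal(\lambda):=(1-\chi_{r_2})\,r^2\hat L(\chi_\delta\lambda^\pm)\qquad\text{on }\Sigma^\pm .
\]
These functions play the role of the extended substitute kernel in \cite{Wi}. We orient $\iota$ by the unit normal $\nu$ that points up on $\Sigma^+$ and down on $\Sigma^-$. We write $H$ for its mean curvature in $\hat g$, and $\Lcal$ for $r^2$ times its Jacobi operator.

\subsection*{The mean curvature and the Jacobi operator}
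The estimates below come from Taylor's formula for smooth functions of the data. The cancellations used hold for all values of the parameters, so the estimates hold for parameter derivatives as well.

\begin{prop}[Estimate of the initial mean curvature]
\label{Hest}
With $\lambda$ as in \eqref{sheets}, $r^2H-\Wcal(\lambda)$ is $\Os(\tau^{5/4})$ in $\Ycal$.
\end{prop}

\begin{proof}
The upward mean curvature of a graph $z=f$ is $\hat Lf$ plus terms of the types
\[
f\,\nabla^2f,\qquad\nabla f\,\nabla f,\qquad f\,\nabla f,\qquad f^2,\qquad\nabla f\,\nabla f\,\nabla^2f,
\]
with smooth coefficients. We have $f^\pm=\Os(\tau)$ and $\hat L\varphi=0$. Together with \eqref{overlap} this gives, on $\{r\ge r_1/2\}$,
\[
r^2H-\Wcal(\lambda)=\Os(\tau^2+\tau^3/r^2)=\Os(\tau^{5/4}r^{3/2}).
\]

On $\{r\le r_1\}$ we have $\Wcal(\lambda)=\Os(\tau r^2)$, and $\tau r^2\le\tau^{5/4}r^{3/2}$. It is therefore enough to prove that there
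\begin{equation}
\label{neckH}
r^2H=\Os(\tau^2)\qquad\text{and}\qquad(r^2H)^{\mathrm{odd}}=\Os(\tau r^2).
\end{equation}
In this region $\iota$ is a Euclidean catenoid. Let $\nu_E$ be its Euclidean normal, $\nu_E^\top$ the horizontal part of $\nu_E$, and $A_E$ its Euclidean second fundamental form. Then
\[
z=\Os(\tau),\qquad\nu_E^\top=\Os(\tau/r),\qquad A_E=\Os(\tau/r^2).
\]
The metric is $\hat g=dz^2+\abs{dx}^2-2zA_0+\Os(r^2)$, where $A_0$ is the second fundamental form of $\Sigma$ at $p_i$. We can write
\[
H=H_1(x,z,\nu_E)\cdot A_E+H_0(x,z,\nu_E),
\]
where $H_1$ depends on the value of $\hat g$ and $H_0$ on its $1$-jet. As $A_E$ is traceless, the first term is $zB(\nu_E)\cdot A_E+\Os(\tau)$, with $B$ determined by $A_0$. As $\Sigma$ is minimal, $H_0(x,0,\pm\partial_z)=0$, and so the second term is $H_0(0,0,\nu_E)+\Os(\abs{z}+r\abs{\nu_E^\top})$. Thus
\[
r^2H=r^2\left(zB(\nu_E)\cdot A_E+H_0(0,0,\nu_E)\right)+\Os(\tau r^2).
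\]

The $1$-jet of $\hat g$ at $p_i$ is invariant under $x\mapsto-x$. Hence $H_0(0,0,\nu_E)$ is even in $\nu_E^\top$, and so it is $\Os(\tau^2/r^2)$. This gives the first bound in \eqref{neckH}. By the same invariance the displayed main term is unchanged by $\theta\mapsto\theta+\pi$ when $b_i=0$. The tilt $b_i=\Os(\tau)$ changes $z$, $\nu_E$, and $A_E$ by $\Os(\tau r)$, $\Os(\tau)$, and $\Os(\tau^2/r^2)$ respectively. It therefore changes the main term by $\Os(\tau^2r)=\Os(\tau r^2)$, which gives the second bound.
\end{proof}

\begin{lemma}[Comparison with the model operators]
\label{models}
Let $\Lcal_C:=\partial_t^2+\partial_\theta^2+2\sech^2t$. The coefficients of $\Lcal-\Lcal_C$ are $\Os(\tau)$ on $\{r\le8r_1\}$. The coefficients of $\Lcal-r^2\hat L$ are $\Os(\tau^{1/2})$ on $\Sigma^\pm\cap\{r\ge r_2\}$.
\end{lemma}

\begin{proof}
The operator $\Lcal_C$ is $r^2$ times the Euclidean Jacobi operator of $C_i$. On $\{r\le8r_1\}$, by \eqref{overlap} and the expansion of $\hat g$, the induced metric differs from that of $C_i$ by a relative error $\Os(\abs{z}+r^2)=\Os(\tau)$. The second fundamental form differs from $A_E=\Os(\tau/r^2)$ by $\Os(1)$, so the zeroth order coefficients differ by $\Os(\tau+r^2)$. On $\{r\ge r_2\}$ the surface is a graph of height $\Os(\tau)$, up to a horizontal reparametrization of size $\Os(\tau^2)$. Its metric and its zeroth order coefficient then differ from those of $\Sigma$, at scale $r$, by $\Os(\tau+\tau^2/r^2)$.
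\end{proof}

\section{The linearized operator}
\label{linop}

\subsection*{The model problems}

\begin{lemma}[Solutions on the catenoid]
\label{catsol}
There is a linear map taking each $f\in\Ycal$ to a solution $v_1$ of $\Lcal_Cv_1=\chi_{r_1}f$ on each cylinder, whose $C^{2,1/2}$ norm on $\{r\le8r_1\}$ is $\Os(r_1^{3/2})\norm{f}_\Ycal$.
\end{lemma}

\begin{proof}
Let $\norm{f}_\Ycal=1$ and expand in Fourier modes in $\theta$. The source is bounded by $Cr_1^{3/2}$. For each mode $j$ with $\abs{j}\ge2$ we take the bounded solution. By the maximum principle it is at most $Cr_1^{3/2}/(j^2-2)$, and these bounds are summable.

For $\abs{j}\le1$ we take the solution with zero Cauchy data at $t=0$. When $j=0$ the homogeneous solutions are $\tanh t$ and $1-t\tanh t$. Since $\abs{t}\le Cn$, variation of constants gives the bound $Cn^2r_1^{3/2}$. When $\abs{j}=1$ the homogeneous solutions are $\sech t$ and $\sinh t+t\sech t$, and the source is bounded by $Cr^{3/2}$ because these modes are odd. The solution is then at most
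\[
C\int_0^{\abs{t}}e^{\abs{t}-t'}\left(\tau e^{t'}\right)^{3/2}dt'\le Cr^{3/2}.
\]
Schauder estimates complete the proof. The solution operator on the cylinder does not depend on the parameters.
\end{proof}

\begin{lemma}[Solutions on the sheets]
\label{sheetsol}
Put $\varrho:=r+r_1$, and let $F$ be a function on $\Sigma$ whose $C^{0,1/2}$ norm at scale $\varrho$ is $\Os(\varrho^{-1/2})$. Let $l_i$ be the first-order Taylor polynomial of $\hat L^{-1}F$ at $p_i$, and set $v_2:=\hat L^{-1}F-\chi_\delta l$. Then $l_i=\Os(1)$, and the $C^{2,1/2}$ norm of $v_2$ at scale $r$ is $\Os(r^2\varrho^{-1/2})$.
\end{lemma}

\begin{proof}
The Green representation shows that $\hat L^{-1}F$ is $\Os(1)$ in $C^1$. This bounds $l_i$, and it bounds $v_2$ on $\{r\geq\delta/4\}$. Sources at distance at least $\delta$ from $p_i$ contribute $\Os(r^2)$ to $v_2$ near $p_i$.

For the remaining sources, subtract from $G(p,p')$ its first-order Taylor polynomial in $p$ at $p_i$, and write $r=r(p)$, $r'=r(p')$. By \eqref{Hadamard} the remainder is bounded, up to a power of $n$, by $(r/r')^2$ if $r'\ge2r$ and by $\abs{\log d(p,p')}+\abs{\log r'}+r/r'$ if $r'\le2r$. Integrating against $\varrho(p')^{-1/2}$ gives $\abs{v_2}\le n^C\varrho^{3/2}$, because $\abs{\log\varrho}\le Cn$. Schauder estimates at scale $\varrho$ then bound $\nabla^2v_2$ by $n^C\varrho^{-1/2}$ in $C^{0,1/2}$ at that scale. As $v_2$ has vanishing $1$-jet at $p_i$, the bound at scale $r$ follows.

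A parameter derivative of $v_2$ again has vanishing $1$-jet at each $p_i$. Differentiating the equation $\hat L(v_2+\chi_\delta l)=F$ shows that the derivatives of $v_2$ and $l$ solve a problem of the same form, with source $\Os(\varrho^{-1/2})$ by the bound just proved. We conclude by induction on the order of the derivative.
\end{proof}

\subsection*{Global solutions}

\begin{prop}[An approximate right inverse]
\label{parametrix}
There are linear maps $\Rcal:\Ycal\to\Xcal$, $l:\Ycal\to(\R^3)^{2n}$, and $\Ecal:\Ycal\to\Ycal$ such that
\[
\Lcal\Rcal f=f-\Wcal(lf)+\Ecal f .
\]
In operator norm, $\Rcal$ and $l$ are $\Os(1)$ and $\Ecal$ is $\Os(\tau^{1/8})$.
\end{prop}

\begin{proof}
Let $\norm{f}_\Ycal=1$ and take $v_1$ from Lemma \ref{catsol}. The function $f_2:=f-\Lcal_C(\chi_{2r_1}v_1)$ vanishes on $\{r\le r_1\}$ and is $\Os(r^{3/2})$ in $C^{0,1/2}$. On each sheet we apply Lemma \ref{sheetsol} to $F=r^{-2}f_2$, extended by zero over the discs. This yields $v_2$ and $lf:=(l_i^\pm)$, and we set
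\[
\Rcal f:=\chi_{2r_1}v_1+(1-\chi_{r_2})v_2 .
\]
Since $(1-\chi_{r_2})r^2\hat Lv_2=f_2-\Wcal(lf)$, the asserted identity holds with
\[
\Ecal f=(\Lcal-\Lcal_C)(\chi_{2r_1}v_1)+(\Lcal-r^2\hat L)\left((1-\chi_{r_2})v_2\right)-[r^2\hat L,\chi_{r_2}]v_2 .
\]
We estimate each term with the weight $r^{3/2}$, using Lemma \ref{models}. The first is $\Os(\tau r_1^{3/2})=\Os(\tau^{1/4}r^{3/2})$, since $r\ge\tau/2$. The second is $\Os(\tau^{1/2}r^{3/2})$. The third is supported where $r_2\le r\le2r_2$, and there it is $\Os(r^2r_1^{-1/2})=\Os(\tau^{1/8}r^{3/2})$.
\end{proof}

\section{The main theorem}
\label{main}

\subsection*{The nonlinear terms}
For a small function $v$ on $S$ let $\iota[v]:=\exp_\iota(v\nu)$, and let $H[v]$ be its mean curvature in $\hat g$.

\begin{prop}[Solution modulo the matching conditions]
\label{reduction}
For every configuration there are a smooth function $v$, which is $\Os(\tau^{5/4})$ in $\Xcal$, and affine functions
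\[
\tilde\lambda_i^\pm=\lambda_i^\pm+\Os(\tau^{5/4}),
\]
all depending smoothly on the parameters, such that $r^2H[v]=\Wcal(\tilde\lambda)$. For the configurations \eqref{corrected} the map $\iota[v]$ is an embedding. As $n\to\infty$ its image converges to $\Sigma$ in Hausdorff distance and its area tends to $2\abs{\Sigma}$.
\end{prop}

\begin{proof}
Write $r^2H[v]=r^2H+\Lcal v+\Qcal(v)$. Rescaling by $1/r$ shows that, on each unit ball, $\Qcal(v)/r$ is a smooth function of the $2$-jet of $v/r$ that vanishes to second order, with derivatives $\Os(1)$. Now
\[
\frac{(r+r_1)^{3/2}}{r}\le C\tau^{-1/4},\qquad\frac{(r+r_1)^3}{r}\le C\tau^{-1}r^{3/2}.
\]
So on the ball $\norm{v}_\Xcal\le\tau$ the map $\Qcal:\Xcal\to\Ycal$ vanishes to second order at $0$, and its $j$th derivative is $\Os(\tau^{-1-(j-2)/4})$ for each $j\ge2$. By Propositions \ref{Hest} and \ref{parametrix} the map
\[
f\mapsto\Wcal(\lambda)-r^2H-\Ecal f-\Qcal(\Rcal f)
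\]
is a contraction of the ball $\norm{f}_\Ycal\le\tau^{9/8}$, and its fixed point $f$ has norm at most $n^C\tau^{5/4}$. Differentiating the fixed point equation repeatedly gives $f=\Os(\tau^{5/4})$. We take $v:=\Rcal f$ and $\tilde\lambda:=\lambda-lf$. Smoothness follows from elliptic regularity.

Now consider \eqref{corrected}. On $\{r\le10\tau_i\}$ the map $\iota[v]/\tau_i$ is $C^1$-close to a fixed compact piece of the standard catenoid. On $\{r\ge5\tau_i\}$ the image consists of two graphs over $\Sigma$. By \eqref{positive} and \eqref{overlap}, and because $v=o(\tau)$, they are at least $\tau$ apart. Thus $\iota[v]$ is an embedding. The convergence is clear from the construction.
\end{proof}

\subsection*{Families that are minimal to high order}

\begin{prop}[Exact balancing of the jets]
\label{highorder}
Let $k\ge4$ and $\epsilon>0$. For every sufficiently large $n$ there are a metric $\hat g=e^{2\psi}g$ with $\norm{\psi}_{C^k}<\epsilon$ and a smooth family of embedded surfaces $S_s$, defined for $s$ near $0$ and of the form given by Proposition \ref{reduction}, with the following properties. The mean curvature of $S_s$ in $\hat g$ is $O(s^{k+1})$, and the normal velocity of the family at $s=0$ is not identically zero.
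\end{prop}

\begin{proof}
Take $J=k$ in Section \ref{balancing}, and then take $Q>4C_0+4k+20$ so large that \eqref{positive} holds. Apply Proposition \ref{reduction} to \eqref{corrected}, with parameters $(s,\zeta)$. Let $\tilde\Psi(\zeta)$ be the list of the $J$-jets at $s=0$ of the functions $\tilde\lambda_i^\pm/\tau$. Then $\tilde\Psi-\Psi=\Os(\tau^{1/4})$. By Lemma \ref{jets} the map
\[
\zeta\mapsto\zeta-D\Psi(0)^{-1}\tilde\Psi(\zeta)
\]
is a contraction of the ball $\abs{\zeta}\le n^{-Q/2}$. At its fixed point $\tilde\lambda=O(s^{k+1})$, and hence $H[v]=O(s^{k+1})$.

The metric $\hat g=g[V,\omega]$ does not depend on $s$. We have $V-V_0=O(n^{-1/2})$ and $\norm{\omega}_{C^{k+2}}\le Cn^{2k+4-Q/2}$, so $\psi\to0$ in $C^k$ by \eqref{conformal}. Finally, the $i$th waist moves with velocity $\gamma'(y_i)+o(1)$, and along the waist the normal is within $o(1)$ of the horizontal radial direction. So the normal velocity does not vanish identically.
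\end{proof}

\subsection*{From high order to exact families}
From here on $n$ is fixed and no uniformity is needed. We write $\Mcal(g)$ for the space of closed connected embedded $g$-minimal surfaces, with the topology of smooth convergence with multiplicity one.

\begin{lemma}[Flattening]
\label{flatten}
Let $k\geq1$, and let $S_s$ be a smooth family of closed, connected, two-sided, embedded surfaces in $(M,\hat g)$. Suppose that its mean curvature is $O(s^{k+1})$ and that its normal velocity $v_0$ at $s=0$ is not identically zero. Let $K\subset\R$ be compact and nonempty. Then there are smooth functions $\psi$, arbitrarily small in $C^k$, such that $\Mcal(e^{2\psi}\hat g)$ has an open subset homeomorphic to $K$, consisting of surfaces arbitrarily close to $S_0$.
\end{lemma}

\begin{proof}
The surface $S_0$ is minimal and $v_0$ lies in the kernel $\Kcal$ of its Jacobi operator. We write nearby surfaces as normal graphs over $S_0$, and $S_s$ as the graph of $f_s$. Reversing $s$ if necessary, choose a disc $D\subset S_0$ with $v_0>0$ on $\overline D$. Fix a nonzero $\beta\ge0$ in $C_c^\infty(D)$.

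\emph{Step 1: an arc of minimal surfaces.}
By unique continuation $\beta\Kcal$ is a complement to the range of the Jacobi operator. The implicit function theorem therefore lets us change $f_s$ by $O(s^{k+1})$ so that the mean curvature $H_s$ of $S_s$ lies in $\beta\Kcal$. It is still $O(s^{k+1})$.

Over $D$ the surfaces $S_s$ with $\abs{s}$ small foliate an open set. There we use coordinates $(y,s)$, with $y\in D$ constant along the orthogonal trajectories of the foliation. Then $\hat g=a^2ds^2+h_s$, with $a=v_0$ at $s=0$. For small $s$ the support of $H_s$ lies over a fixed compact subset of $D$. Under a conformal change $e^{2\psi}$ the mean curvature becomes $e^{-\psi}(H-2\partial_\nu\psi)$. Set
\[
\psi_1(y,s):=\frac12\,\chi\!\left(\frac{\abs{s}}{\epsilon}\right)\int_0^sa(y,s')\,H_{s'}(y)\,ds',
\]
extended by zero. The integral is $O(s^{k+2})$, so $\norm{\psi_1}_{C^k}=O(\epsilon^2)$. The surfaces $S_s$ with $\abs{s}\le\epsilon$ are minimal for $g_1:=e^{2\psi_1}\hat g$. We fix $\epsilon$ small.

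\emph{Step 2: reduction to nullity one.}
For small $b>0$ let $g_2:=e^{2\psi_2}g_1$, where $\psi_2:=b\,\chi(2\abs{s}/\epsilon)\beta(y)$. The surfaces $S_s$ with $\abs{s}\le\epsilon/2$ remain minimal, since $\partial_s\psi_2=0$ along them. Because the leaves are $g_1$-minimal, their $g_1$ area form in the coordinates $y$ is independent of $s$. It follows that the second variations at $S_0$ of the areas for $g_2$ and $g_1$ are related by
\[
B_b(v,v)=B_0(v,v)+\int_D\left(e^{2b\beta}-1\right)v_0^2\abs{\nabla(v/v_0)}^2 .
\]
We claim that the kernel of $B_b$ is spanned by $v_0$ for all small $b>0$. Otherwise there are $b_j\to0$ and kernel elements $v_j\perp v_0$ of unit $L^2$ norm, converging to some $v\in\Kcal$. Dividing the equation $B_{b_j}(v_j,v)=0$ by $b_j$ and passing to the limit gives $\int\beta v_0^2\abs{\nabla(v/v_0)}^2=0$. By unique continuation $v$ is a multiple of $v_0$, a contradiction. We fix such a $b$.

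\emph{Step 3: selection of $K$.}
Let $F$ be a smooth function of $s$ with $F'\ge0$, and put
\[
g_3:=e^{2\psi_3}g_2,\qquad\psi_3:=F(s)\,\chi(2\abs{s}/\epsilon)\,\beta(y).
\]
For $\abs{s}<\epsilon/2$ the surface $S_s$ is $g_3$-minimal exactly when $F'(s)=0$. We claim that there is a $C^6$ neighborhood $\Ncal$ of $S_0$ which contains no other $g_3$-minimal surface, for all $F$ sufficiently small in $C^6$.

Let $S'\in\Ncal$ be $g_3$-minimal, with $g_2$ unit normal $\nu'$. Write it as the graph of $f_{s_*}+v$ with $v\perp v_0$. Its mean curvature in $g_2$ is
\[
2F'(s)\,\beta\,\partial_{\nu'}s+2F(s)\,\partial_{\nu'}\beta .
\]
Both the $g_2$ mean curvature and the quantity $\partial_{\nu'}\beta$ vanish when $v=0$. By the fundamental theorem of calculus the equation can thus be written as
\[
Tv=2F'(s)\,\beta\,\partial_{\nu'}s\ge0 .
\]
Here $T$ is a linear operator whose coefficients are as close as we like in $C^3$ to those of the linearization $T_0$ of the $g_2$ mean curvature at $S_0$. By Step 2 the kernel of $T_0$ is spanned by $v_0$, and that of its adjoint by the product $v_*$ of $v_0$ with a positive function. Consequently $T$ is injective on $v_0^\perp$, and there is a function $v'$, uniformly close to $v_*$, with $T^*v'\in\R v_0$. Then $\int v'\,Tv=0$. Since $v'>0$ on $D$, while $Tv$ is nonnegative and supported in $D$, we get $Tv=0$. Hence $v=0$, which proves the claim.

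Now take an affine copy $K'\subset(-\epsilon/2,\epsilon/2)$ of $K$, so close to $0$ that $S_s\in\Ncal$ for all $s\in K'$. Choose $F$ small in $C^{k+6}$, with $F'\ge0$ vanishing exactly on $K'$. Then $\Mcal(g_3)\cap\Ncal=\{S_s:s\in K'\}$, and $\psi:=\psi_1+\psi_2+\psi_3$ is as small in $C^k$ as we like.
\end{proof}

\subsection*{The main theorem}

\begin{theorem}[The main theorem]
\label{mainthm}
Let $\Sigma$ be a closed, connected, two-sided, embedded minimal surface in a closed Riemannian $3$-manifold $(M,g)$, and assume that $\abs{A}^2+\Ric(\nu,\nu)>0$ on $\Sigma$. Let $K\subset\R$ be compact and nonempty, let $k\geq4$ be an integer, and let $\epsilon>0$. There is $n_0$ such that for every $n\ge n_0$ there is $\psi\in C^\infty(M)$, with $\norm{\psi}_{C^k}<\epsilon$, for which $\Mcal(e^{2\psi}g)$ has an open and closed subset homeomorphic to $K$. The surfaces in this subset are two-sided, have Euler characteristic $2e(\Sigma)-2n$, lie within distance $\epsilon$ of $\Sigma$, and have area less than $2\abs{\Sigma}+\epsilon$. If $K$ is an interval, they form a smooth one-parameter family.
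\end{theorem}

\begin{proof}
We make three conformal changes, each as small in $C^k$ as we like. The first, described after \eqref{conformal}, makes $\Delta+V_0$ invertible. The second is that of Proposition \ref{highorder}, and the third is that of Lemma \ref{flatten}. The resulting open subset is compact and therefore closed. The remaining assertions follow from Proposition \ref{reduction} and from the description of the subset as $\{S_s:s\in K'\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{introthm}]
A closed $3$-manifold of positive Ricci curvature has vanishing first Betti number and vanishing Euler characteristic, so it is orientable. By a theorem of Ketover, Marques, and Neves \cite{KMN}, a closed orientable $3$-manifold of positive Ricci curvature contains a closed orientable embedded minimal surface $\Sigma$, which we may take to be connected. It is two-sided and satisfies the hypothesis of Theorem \ref{mainthm}. Choose $k$ and $\epsilon\le1$ so that $e^{2\psi}g\in\mathcal U$ whenever $\norm{\psi}_{C^k}<\epsilon$. If $\Sigma$ has genus $m_0$, the surfaces of Theorem \ref{mainthm} have genus $2m_0+n-1$, which takes every sufficiently large value. Their areas are less than $2\abs{\Sigma}+1$.
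\end{proof}

\end{document}
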